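\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\SLE}{\mathrm{SLE}}

\begin{document}

\title[Conformal invariance and entanglement]{Conformal invariance and entanglement.\\
The logarithmic law for the Heisenberg and Potts chains.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A critical quantum spin chain is expected to be described at large scales by a conformal field theory. One of the best known predictions of this picture concerns the entanglement entropy of the ground state. For a block of $L$ consecutive spins it should grow like
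\begin{equation}\label{law}
\cS\sim\frac c3\log L,
\end{equation}
where $c$ is the central charge. The formula was derived in field theory by Holzhey, Larsen and Wilczek \cite{HLW}, and was brought to spin chains in \cite{VLRK,Kor,CC}. It is now a standard way to measure $c$.

As far as we know, \eqref{law} has been proved only for chains equivalent to free fermions, where it reduces to asymptotics of Toeplitz determinants \cite{JK,KM}. The physics derivation writes integer moments of the reduced density matrix as partition functions on branched covers, and then differentiates in the number of sheets. We know of no justification of this procedure for an interacting critical chain.

In this paper we prove \eqref{law} for the spin $1/2$ Heisenberg antiferromagnet, with $c=1$. We also prove it for the critical three- and four-state Potts chains, with $c=4/5$ and $c=1$.

The ground states of these chains are partition functions of the critical random cluster model on the square lattice. Smirnov \cite{Smi} proved the conformal invariance of an observable of this model for $q=2$, and proposed a program for other $q$. Convergence of the interface to $\SLE$ was obtained for $q=2$ in \cite{CDHKS}, and for all $1\le q\le4$ in the recent preprint \cite{OAI}. For $q=4$ see also \cite{ADHLM}. We take this convergence as an input, and use it exactly once.

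The proof has two parts, and involves no continuation in the number of sheets. The first part uses only crossing estimates. We show that the Schmidt spectrum at a cut is nearly a product of independent contributions from different scales. So the entropy is almost additive over scales, and the logarithm of a typical eigenvalue is sharply concentrated.

The second part locates this typical eigenvalue for a fixed, large range of scales. From convergence to $\SLE$ we deduce that the partition function of a polygon depends on its shape through the conformal anomaly. Polygons attached to one side of the cut then give test vectors, which in the limit span the vacuum module of the Virasoro algebra. They account for only a small fraction of the spectrum. Because of the concentration, this fraction determines the entropy.

Several ideas come from earlier work. Loop representations of such chains were studied by Aizenman and Nachtergaele \cite{AN}. Grimmett, Osborne and Scudo \cite{GOS} used mixing of a random cluster model to bound the entanglement of the non-critical quantum Ising chain. Replacing the cut point by a small hole, which produces a boundary conformal spectrum, is familiar in physics \cite{HLW,OT,CT}, as are Baxter's corner transfer matrices \cite{Bax}. The restriction property of $\SLE$ is due to Lawler, Schramm and Werner \cite{LSW}. Its relation to Virasoro modules is due to Friedrich and Werner \cite{FW} and to Bauer and Bernard \cite{BB}.

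The theorem is stated in Section~\ref{sec:results}. In Section~\ref{sec:tiles} we write ground states as partition functions, and in Section~\ref{sec:scales} we separate the scales. The anomaly is established in Section~\ref{sec:anomaly} and applied in Section~\ref{sec:count}. Section~\ref{sec:limit} finishes the proof. Two a priori estimates are proved in Appendix~\ref{app:apriori}, and the facts about the Virasoro algebra are collected in Appendix~\ref{app:vir}.

\section{Statement of results}\label{sec:results}

We work on a ring of $N$ sites. The Heisenberg chain has a spin $1/2$ at each site, $N$ is even, and
$$H=\sum_{j}\vec S_j\cdot\vec S_{j+1}.$$
The critical $q$-state Potts chain, $q\in\{2,3,4\}$, has a copy of $\mathbb C^q$ at each site, and
$$H=-\sum_j\sum_{k=1}^{q-1}\big(\tau_j^k+\sigma_j^k\sigma_{j+1}^{-k}\big).$$
Here $\sigma$ is diagonal with the $q$-th roots of unity as entries, and $\tau$ is the cyclic shift. For the Heisenberg chain we set $q=4$. Define
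$$\kappa:=\frac{4\pi}{\arccos(-\sqrt q/2)},\qquad c:=\frac{(3\kappa-8)(6-\kappa)}{2\kappa},$$
so that $c=\frac12,\frac45,1$ for $q=2,3,4$.

In each case the ground state is unique. Let $p_1\ge p_2\ge\dots$ be the eigenvalues of its reduced density matrix on $L$ consecutive sites, and let $\cS_L:=-\sum p_i\log p_i$.

\begin{thm}\label{thm:main}
For each of these chains, as $L\to\infty$, uniformly in $N\ge2L$,
$$\cS_L=\Big(\frac c3+o(1)\Big)\log L .$$
Moreover, for every $\epsilon>0$ the sum of the $p_i$ lying outside $[L^{-c/3-\epsilon},L^{-c/3+\epsilon}]$ tends to zero.
\end{thm}

\begin{rem}
By uniformity the theorem also holds for the infinite chain. The second statement implies that the number of Schmidt vectors needed to approximate the ground state with a fixed accuracy is $L^{c/3+o(1)}$. For $q=2$ the chain is the critical Ising chain, which is free. We make no claim about the constant term of $\cS_L$, or about the coefficients of the R\'enyi entropies.
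\end{rem}

The input from conformal invariance is part (i) of the main theorem of \cite{OAI}.

\begin{thm}[\cite{OAI}]\label{thm:sle}
Let $1\le q\le4$, and let $D$ be a bounded Jordan domain with boundary points $a,b$. Approximate it by simple polygons of the square lattice of mesh $\delta$, whose marked boundaries converge uniformly as parametrized curves. Take the critical random cluster model, wired on one boundary arc and free on the other. Then as $\delta\to0$ its interface converges in law, uniformly up to reparametrization, to the chordal $\SLE_\kappa$ in $(D,a,b)$.
\end{thm}

Throughout, $C$ denotes large and $\alpha$ small positive constants, which may change from line to line.

\section{Ground states as partition functions}\label{sec:tiles}

Call the unit squares of $\mathbb Z^2$ \emph{tiles}. Color a vertex black if the sum of its coordinates is even, and white otherwise. A \emph{surface} is a finite collection of tiles glued along some of their sides, with matching colors. It need not be planar or connected, but all our surfaces have total genus at most two. All corners and cuts that we introduce have even coordinates.

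In the Potts case every black vertex carries one of $q$ spins, and the spins on the boundary equal $1$. A tile has weight $1+\sqrt q$ if its two black corners agree, and weight $1$ otherwise.

In the Heisenberg case every side carries a variable in $\{0,1\}$. A tile with sides $s_1,\dots,s_4$, in cyclic order, has weight $\delta_{s_1s_2}\delta_{s_3s_4}+\delta_{s_2s_3}\delta_{s_4s_1}$. Two boundary sides meeting at a white vertex carry the same value.

Let $Z(\Sigma)$ be the partition function of a surface $\Sigma$. If on some boundary segments, called \emph{legs}, we prescribe the variables instead, we obtain a real tensor. Gluing along legs is contraction of tensors. So the squared Hilbert--Schmidt norm of a tensor is the partition function of the \emph{double}, which is the surface glued to its mirror image along the legs.

Each tile contains one black diagonal. Let $\phi_\Sigma$ be the critical random cluster measure on these diagonals, with weights $q^{|\omega|/2+\#\mathrm{clusters}}$ and wired boundary. The boundary components are wired together in the Potts case, and separately in the Heisenberg case. In the Potts case $Z$ is the sum of these weights, up to a constant. In the Heisenberg case $Z=\sum_\omega2^{\#\mathrm{loops}}$. By Euler's formula its terms are proportional to the same weights times $q^{-g(\omega)}$, where $g(\omega)$ is the genus of a thickening of $\omega$.

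Opening all diagonals in a set $S$ of tiles turns its boundary into a wired one. Hence, if $\Sigma$ has genus zero and every component of $S$ touches $\partial\Sigma$,
\begin{equation}\label{remove}
Z(\Sigma\setminus S)/Z(\Sigma)=a_S\,\phi_\Sigma(S\text{ is open}).
\end{equation}
The factor $a_S$ depends only on $S$ and on which of its sides lie on $\partial\Sigma$. Without the two assumptions, \eqref{remove} holds up to a bounded factor, provided $S$ has boundedly many components. In particular, deleting boundedly many tiles changes $Z$ by a bounded factor. The same is true of splitting a black vertex in two. This may happen in the Potts case where two cuts meet, and we will not mention it again.

A \emph{symmetric domain} is a surface $\Omega$ in the plane or on a vertical cylinder, invariant under reflection in the real axis. Its \emph{slice} is its intersection with that axis. Its \emph{state} $\psi_\Omega$ is the normalized tensor of its lower half, with the slice as a leg.

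\begin{lem}\label{lem:ground}
Let $\Omega$ be a cylinder with $N$ variables on its slice. As its height tends to infinity, $\psi_\Omega$ tends to the ground state of the chain, up to unitaries acting on single sites.
\end{lem}

\begin{proof}
After flipping alternate variables, the Heisenberg weights become the six-vertex weights $(1,1,2)$. Their transfer matrix commutes with $H$, once every other spin is rotated by $\pi$. In the Potts case the transfer matrix across two rows commutes with $H$. Both facts follow from the star-triangle relation \cite{Bax}.

Restrict to zero magnetization in the first case, and take the whole space in the second. This space contains the ground state \cite{LM} and the nonnegative vector given by the bottom boundary. On it $H$ is irreducible with nonpositive off-diagonal entries, and the transfer matrix is primitive. So the ground state is positive, and is the Perron--Frobenius vector of the transfer matrix.
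\end{proof}

All estimates below are uniform in the height, so we identify the ground state with the state of a tall cylinder.

Write $Q_r:=[-r,r]^2$, and let $\cA(r,R)$ be $Q_R$ with the interior of $Q_r$ removed. Thus $\cA(0,R)=Q_R$. A \emph{neck of ratio $K$} is a copy of some $\cA(r,Kr)$. To \emph{punch a hole} is to remove a copy of some $Q_r$.

The next two lemmas are consequences of crossing estimates, and are proved in Appendix~\ref{app:apriori}.

\begin{lem}\label{lem:neck}
Suppose that $\Sigma$ has genus zero and contains a copy of $Q_{Kr}$, and let $S=Q_r$. Or suppose that $\Sigma$ contains a copy of $\cA(r/K,Kr)$, that it has genus zero or acquires it when cut along this neck, and let $S=\cA(r,r+2)$. In both cases
$$Z(\Sigma\setminus S)/Z(\Sigma)=a\,\big(1+O(K^{-\alpha})\big),$$
where $a$ does not depend on the rest of $\Sigma$.
\end{lem}

Call a horizontal or vertical segment of length $l$ in $\Sigma$ \emph{$K$-good} if, in coordinates where it is $[0,l]$, the surface contains the lens
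$$\{0\le x\le l,\ |y|\le\max(l/K,10)+\tfrac14\min(x,l-x)\},$$
and both ends of the lens lie on $\partial\Sigma$.

\begin{lem}\label{lem:reglue}
Cut $\Sigma$ along boundedly many $K$-good segments with disjoint lenses, and glue the resulting sides in another way to get $\Sigma'$. Then $Z(\Sigma')\le K^CZ(\Sigma)$.
\end{lem}

\section{Separation of scales}\label{sec:scales}

Take a unit vector $\psi$ and a set $A$ of sites, and let $p_1\ge p_2\ge\dots$ be the eigenvalues of the reduced density matrix $\rho_A$. Let $X$ be the random variable equal to $-\log p_i$ with probability $p_i$. Then $\EE X$ is the entropy, and $\EE e^{X/2}=\sum\sqrt{p_i}$. The law of $X$ is the same for $A$ and for its complement. For a product state it is the law of an independent sum.

Put $t_A(m):=\sum_{i>m}p_i$. This is the squared distance from $\psi$ to the vectors of Schmidt rank at most $m$. At most $e^x$ eigenvalues are larger than or equal to $e^{-x}$, so for $K\ge1$
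\begin{equation}\label{tail}
t_A(e^x)\le\PP(X>x)\le t_A(e^x/K)+1/K .
\end{equation}
We write $X\approx_KX'$ if for all $x$
$$\PP(X>x+C\log K)\le\PP(X'>x)+CK^{-\alpha},$$
and the same holds with $X$ and $X'$ exchanged. By \eqref{tail}, this relation holds in the following two situations.
\begin{enumerate}
\item[(a)] The two density matrices are $O(K^{-\alpha})$-close in trace norm.
\item[(b)] The vector is the same, the two sets are $E\cup J$ and $E$, and $t_J(K^C)=O(K^{-\alpha})$.
\end{enumerate}
Indeed, in (b) a projection of rank $K^C$ acting on $J$ moves $\psi$ by $O(K^{-\alpha})$. After this projection, moving $J$ across the cut changes Schmidt ranks by a factor of at most $K^C$.

\begin{lem}\label{lem:rank}
Let $J$ be a part of the slice of a symmetric domain $\Om$. Suppose that at most three segments divide the lower half of $\Omega$ into a part adjacent to $J$ and a part adjacent to the rest of the slice. Suppose that these segments and their mirror images are $K$-good, with disjoint lenses. Then the eigenvalues of $\rho_J$ satisfy $\sum\sqrt{p_i}\le K^C$, and so $t_J(m)\le K^C/m$.
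\end{lem}

\begin{proof}
View the tensor of the lower half as a matrix $\Psi$ from $J$ to the rest of the slice. The division gives $\Psi=O_1O_2$, so in Schatten norms $\|\Psi\|_1\le\|O_1\|_2\|O_2\|_2$. The disjoint union of the doubles of the two parts is a regluing of $\Omega$ along the segments and their mirror images. By Lemma~\ref{lem:reglue},
$$\|O_1\|_2^2\|O_2\|_2^2\le K^CZ(\Omega)=K^C\|\Psi\|_2^2 .$$
For the last claim use $\sqrt{p_{m+1}}\le\frac1m\sum\sqrt{p_i}$.
\end{proof}

Let $X_L$ be the variable $X$ for the block in Theorem~\ref{thm:main}. Let $X(r,R)$ be the one for the state of $\cA(r,R)$ and the negative half of its slice. Set $\cS(r,R):=\EE X(r,R)$ and $\ell:=\log(R/\max(r,1))$. Then
\begin{equation}\label{moment}
\EE e^{X(r,R)/2}\le e^{C\ell},\qquad \EE e^{X_L/2}\le L^C .
\end{equation}
For the first bound divide along the vertical axis. For the second divide along three sides of the square below the block. Some segments then end at interior points. We delete the tiles within a bounded distance of these points before applying Lemma~\ref{lem:reglue}, which costs a bounded factor in each partition function.

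The next lemma says that density matrices do not feel distant changes of the domain, even when the changes affect the slice.

\begin{lem}\label{lem:local}
Suppose that the symmetric domains $\Omega$ and $\Omega'$ both consist of a near part, one or two necks of ratio $K$ centered on the real axis, and a far part. The near and far parts are joined only through the necks, and the domains differ only in their far parts. Then the reduced density matrices on the slice of the near part are $O(K^{-\alpha})$-close in trace norm.
\end{lem}

\begin{proof}
In each neck draw the square contour at the middle scale. Let $K_1:=K^\theta$, with a small $\theta>0$. In both domains punch holes at the corners of the contours, $K_1$ times smaller than the contours. The squared scalar product of the states before and after punching is
$$\frac{Z(\text{lower holes only})^2}{Z(\text{no holes})\,Z(\text{all holes})}=1-O(K_1^{-\alpha}),$$
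by Lemma~\ref{lem:neck}. So we may work with the punched domains, at the price of an error $O(K_1^{-\alpha})$.

Let $O$ be the lower half of the region on the near side of the contours, viewed as a matrix from the lower arcs of the contours to its slice. Let $G$ be the whole region on the far side, viewed as a matrix from the upper arcs to the lower arcs. Let $G'$ be its counterpart in $\Omega'$. The unnormalized density matrices on the near side of the contours are $OGO^T$ and $OG'O^T$.

Now $\|O\|_4^4$ and $\|G\|_2^2$ are the partition functions of the near and of the far region, each doubled along the contours. Together these doubles form a regluing of two copies of $\Omega$, along segments which are $CK_1$-good. Hence
$$\|O\|_4^2\,\|G\|_2\le K_1^CZ(\Omega).$$

The numbers $\|G\|_2^2$, $\|G'\|_2^2$ and $\langle G,G'\rangle$ are partition functions of surfaces of genus at most one. In these surfaces each far part is attached through necks of ratio at least $K^{1/3}$. Cut all these necks using Lemma~\ref{lem:neck}, starting with a non-separating one if the genus is one. The resulting pieces cancel in the ratio, and we get
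$$\frac{\langle G,G'\rangle^2}{\|G\|_2^2\|G'\|_2^2}=1-O(K^{-\alpha}).$$
So $\|G-bG'\|_2\le CK^{-\alpha}\|G\|_2$ for some $b>0$. By H\"older's inequality,
$$\|OGO^T-b\,OG'O^T\|_1\le CK_1^CK^{-\alpha}Z(\Omega).$$
The trace of $OGO^T$ is $Z(\Omega)$. It remains to take $\theta$ small, to normalize, and to trace out the sites lying in the necks.
\end{proof}

From now on $K,s,R$ are powers of two, $r$ is zero or a power of two, and $K$ is large.

\begin{prop}\label{prop:add}
If $K^3\max(r,1)\le s\le R/K^3$, then
$$X(r,R)\approx_KX(r,s)+X(s,R).$$
If the block occupies a segment of length $l$ and $K^3\le s\in(l/16,l/8]$, then
$$X_L\approx_KX(0,s)+X'(0,s).$$
In both sums the terms are independent, and $X'$ is a copy of $X$.
\end{prop}

\begin{proof}
We first trim each of the domains $\cA(r,R)$, $\cA(r,s)$ and $\cA(s,R)$. Punch holes of half-side $s/K^2$ at those of the points $-s/K$ and $-Ks$ which belong to the domain. Each hole is surrounded by a neck of ratio $K/4$ that avoids the positive half of the slice. By Lemma~\ref{lem:local}, applied to that half, and by (a), the variable $X$ changes only within $\approx_K$.

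Let $J$ be the part of the new slice between $-Ks$ and $-s/K$, and let $E$ be the remainder of its negative half. Separate $J$ from the rest of the slice by the broken line with vertices
\begin{align*}
&(-Ks,0),\ (-Ks,-Ks),\ (-s/K,-Ks),\ (-s/K,0)&&\text{in }\cA(r,R),\\
&(-s/K,0),\ (-s/K,-s)&&\text{in }\cA(r,s),\\
&(-Ks,0),\ (-Ks,-Ks),\ (0,-Ks),\ (0,-s)&&\text{in }\cA(s,R).
\end{align*}
Holes of the same size at the bends, and at their mirror images, would change the state by $O(K^{-\alpha})$, as in the previous proof. With these holes the segments are $K^4$-good, and Lemma~\ref{lem:rank} applies. Therefore $t_J(K^C)=O(K^{-\alpha})$ holds without them too. By (b), in each of the three domains we may replace the negative half of the slice by $E$.

Now compare the punched $\cA(r,R)$ with the disjoint union of the punched $\cA(r,s)$ and $\cA(s,R)$. The set $E$ is the same in both. The necks $\cA(2s/K,s/2)$ and $\cA(2s,Ks/2)$ separate it from $\partial Q_s$, where the two differ. By Lemma~\ref{lem:local}, $\rho_E$ for the first is $O(K^{-\alpha})$-close to $\rho_E$ for the second, which is a tensor product. This proves the first claim.

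For the second claim we may assume that the block is $[0,l]$ with $l$ even, since one site does not matter by (b). Punch holes of half-side $s/K^2$ at $s/K$ and $l-s/K$, and let $J$ be the segment between them. Separating $J$ by three sides of a rectangle of depth $l$, we can discard it as above. What remains of the block lies within distance $s/K$ of its endpoints. Apply Lemma~\ref{lem:local} to the necks $\cA(2s/K,s/2)$ around the two endpoints. It replaces the cylinder by two disjoint copies of $Q_s$, trimmed in the same way as $\cA(0,s)$ above.
\end{proof}

\begin{cor}\label{cor:conc}
Let $\ell$ be large, and let $s$ be a power of two nearest to $Re^{-\ell/2}$. Then
\begin{equation}\label{additive}
|\cS(r,R)-\cS(r,s)-\cS(s,R)|\le C\log\ell .
\end{equation}
Moreover, for every $B$, uniformly in $r$,
\begin{equation}\label{conc}
\PP\big(|X(r,R)-\cS(r,R)|>\ell^{9/10}\big)\le C_B\,\ell^{-B}.
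\end{equation}
\end{cor}

\begin{proof}
Take $K$ comparable to a large power of $\ell$. By \eqref{moment}, all the variables are exponentially unlikely to exceed $C\ell$. Integrating the tails in Proposition~\ref{prop:add} gives \eqref{additive}.

Next split $\cA(r,R)$ into about $\sqrt\ell$ annuli whose logarithmic ratios are about $\sqrt\ell$, and apply the proposition repeatedly. This compares $X(r,R)$ with a sum $Y$ of independent variables. The total shift is $O(\sqrt\ell\log\ell)$, and the error in probability is $O(\sqrt\ell K^{-\alpha})$. So the means also differ by $O(\sqrt\ell\log\ell)$. By \eqref{moment} each term of $Y$ exceeds $C\sqrt\ell$ with probability at most $e^{-\sqrt\ell}$. After truncation, Hoeffding's inequality gives
$$\PP(|Y-\EE Y|>\ell^{4/5})\le C\exp(-\alpha\ell^{1/10}),$$
and \eqref{conc} follows.
\end{proof}

\section{The conformal anomaly}\label{sec:anomaly}

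Let $\mu$ be the Brownian loop measure \cite{LW}, which is conformally invariant. Denote by $m_D(A,B)$ the $\mu$-measure of the loops in $D$ that meet both $A$ and $B$. A \emph{polygon} is a Jordan domain with horizontal and vertical sides and dyadic vertices. We tile it with squares of side $\delta=2^{-k}$.

\begin{prop}\label{prop:anomaly}
Let $U\subset D$ be polygons. Let $S\subset U$ be at a positive distance from $D\setminus U$, and such that $U\setminus S$ and $D\setminus S$ are polygons. Suppose that some common boundary arc of $U$ and $D$ contains $\overline S\cap\partial D$ in its interior. Then
$$\lim_{\delta\to0}\frac{Z(U\setminus S)\,Z(D)}{Z(U)\,Z(D\setminus S)}=\exp\Big(\frac c2\,m_D(S,D\setminus U)\Big).$$
\end{prop}

\begin{proof}
For a wired simply connected lattice domain $V$ put $f(V):=\phi_V(S\text{ is open})$. By \eqref{remove}, we have to find the limit of $f(U)/f(D)$.

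Let $I$ be the common arc, with endpoints $a,b$ that are not corners. Enlarge $D$ along the complementary arc to a polygon $\widehat D$, in which $\partial U\setminus I$ and $\partial D\setminus I$ are crosscuts from $a$ to $b$. Let $P$ be the measure in $\widehat D$ which is wired on $I$ and free elsewhere. Let $P'$ be $P$ conditioned on $S$ being open, that is, the analogous measure in $\widehat D\setminus S$. We use three observations.

First, $f$ is monotone up to changes near $a$ and $b$. Let $B_\epsilon$ be the union of the discs of radius $\epsilon$ around these points, and let $V_1,V_2$ have the part of $I$ outside $B_\epsilon$ on their boundaries. Then
\begin{equation}\label{mono}
V_1\setminus B_\epsilon\subset V_2\quad\text{implies}\quad f(V_1)\ge(1-C\epsilon^\alpha)f(V_2).
\end{equation}
Indeed, with probability $1-O(\epsilon^\alpha)$, open paths in $V_1$ attached to the boundary separate $B_\epsilon$ from $S$. Given the ones closest to $B_\epsilon$, the set $S$ lies in a wired subdomain of $V_2$.

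Second, let $\gamma$ be the interface, and let $\cE$ be an event on which $\gamma$ stays away from $S$. Let $V_\gamma$ be the wired domain containing $S$ that $\gamma$ cuts out. The Markov property gives
\begin{equation}\label{bayes}
\frac{P'(\cE)}{P(\cE)}=\frac{E\,[f(V_\gamma)\mid\cE]}{P(S\text{ is open})}.
\end{equation}

Third, on curves avoiding $S$, the law of $\SLE_\kappa$ in $\widehat D\setminus S$ has density
\begin{equation}\label{restr}
\lambda\exp\Big(\frac c2\,m_{\widehat D}(S,\gamma)\Big)
\end{equation}
with respect to $\SLE_\kappa$ in $\widehat D$, where $\lambda>0$ is a constant \cite{LSW,Law}. For $\kappa>4$ one stops the restriction martingale when $\gamma$ disconnects $S$ from $b$. Its derivative factor tends to one at that time, and afterwards the two curves have the same conditional law.

Let $\cE$ be the event that $\gamma$ stays in a thin neighborhood of a crosscut $\xi$ from $a$ to $b$. Its probability is bounded below as $\delta\to0$, since it can be forced by an open and a dual path running along $\xi$. For all but countably many widths of the neighborhood, Theorem~\ref{thm:sle} and \eqref{restr} give the limit of \eqref{bayes}. (The faces centered at white vertices form a lattice polygon as required there. The boundary conditions differ by one edge at each reflex corner, which by \eqref{shield} does not affect the limit.) As the neighborhood shrinks, this limit tends to $\lambda\exp(\frac c2m_{\widehat D}(S,\xi))$.

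Take $\xi$ close to $\partial U\setminus I$. If $\xi$ runs inside $U$ and the neighborhood is thin enough, then $V_\gamma\setminus B_\epsilon\subset U$ on $\cE$. If it runs outside, then $U\setminus B_\epsilon\subset V_\gamma$. So \eqref{mono} and \eqref{bayes} bound $f(U)$ from both sides, and
$$\frac{f(U)}{P(S\text{ is open})}\longrightarrow\lambda\exp\Big(\frac c2\,m_{\widehat D}(S,\widehat D\setminus U)\Big).$$
The same holds for $D$, with the same $\lambda$. Dividing the two limits proves the proposition.
\end{proof}

\section{Counting Schmidt vectors}\label{sec:count}

In this section the ratio $R/r=e^\ell$ is large and fixed, while $r\to\infty$. Equivalently, the annulus $\cA:=\cA(r,R)$ is fixed and the mesh tends to zero. Constants do not depend on $\ell$.

Let $M$ be the lower half of $\cA$, viewed as a matrix from the positive leg to the negative one. The eigenvalues $p_i$ are the squares of its singular values, divided by $Z(\cA)$.

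The annulus is conformally a cylinder of width $\pi$ and circumference
$$\beta=2\pi^2/(\ell+O(1)).$$
Identify its universal cover with the half-plane $\HH$, so that the positive leg lifts to the unit semicircle and the lower half lifts to $\{1<|z|<e^{\beta/2}\}$. Reflections in the legs then lift to inversions in semicircles.

Let $\cV=\bigoplus\cV_n$ be the irreducible vacuum module of the Virasoro algebra with central charge $c$, graded by $L_0$. For our three values of $c$ it is unitary, and
\begin{equation}\label{cardy}
d(n):=\sum_{k\le n}\dim\cV_k\ge n^{-C}\exp\big(2\pi\sqrt{cn/6}\big)\qquad(n\ge2).
\end{equation}
For $c=1$, $d(n)$ is the number of partitions of $n$. For $c=\frac12,\frac45$, \eqref{cardy} is Cardy's formula \cite{Car}. It follows from the modularity of the characters \cite{RC} and Ingham's Tauberian theorem \cite{Ing}.

A \emph{hull} is a relatively closed subset of $\HH$ with simply connected complement. We consider hulls contained in a disc $\{|z|\le\varrho\}$ with $\varrho<1$, and write $F^*$ for the inversion of $F$ in the unit circle. The following lemma is discussed in Appendix~\ref{app:vir}.

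\begin{lem}\label{lem:vir}
To every hull $F$ there corresponds a vector $V_F$ in the completion of $\cV$, such that $V_{tF}=t^{L_0}V_F$ and
$$\langle V_F,V_{F'}\rangle=\exp\Big(\frac c2\,m_\HH(F,F'^*)\Big).$$
For every $\varrho_0<1$, the vectors $V_F$ with $F\supset\HH\cap\{|z|\le\varrho_0\}$ span a dense subspace.
\end{lem}

Let $S_+:=[-r/2,r/2]\times[r,R]$, and let $S_-$ be its mirror image in the real axis. The \emph{base cap} is the part of $\cA\setminus S_+$ above the positive leg. A \emph{cap} is a polygon contained in it and containing a neighborhood of that leg. A cap lifts to the complement of a hull $F$ in the unit half-disc. Let $F_0$ be the hull of the base cap.

The tensor of a cap is a vector $v_F$ on the positive leg. Reflection in the vertical axis gives a vector $u_F$ on the negative leg.

\begin{lem}\label{lem:gram}
There are positive numbers $a_F$ and $\Lambda$, depending on the mesh, such that for any two caps
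$$\frac{\langle v_F,v_{F'}\rangle}{a_Fa_{F'}}\to\langle V_F,V_{F'}\rangle,\qquad
\frac{\langle u_{F'},Mv_F\rangle}{\Lambda\,a_Fa_{F'}}\to\langle V_{F'},e^{-\beta L_0/2}V_F\rangle .$$
Consequently, for every $n$ and all small enough meshes, $M$ has at least $d(n)$ singular values exceeding $\frac12\Lambda e^{-\beta n/2}$.
\end{lem}

\begin{proof}
Each scalar product on the left is the partition function $Z(F;E)$ of a polygon, which consists of the cap of $F$ and a region $E$ on the other side of the leg. This region is either the reflected cap of $F'$, or the lower half of $\cA$ together with a cap on the negative leg. It lifts to the complement, in the exterior of the unit disc, of a set $\widetilde E$. This set is $F'^*$ in the first case and $(e^{-\beta/2}F')^*$ in the second.

Apply Proposition~\ref{prop:anomaly} to a region $E$ and a smaller region $E_0$, with $S$ the difference of the caps of $F_0$ and $F$. The loops counted there are those that meet $F$ but not $F_0$, and $\widetilde E_0$ but not $\widetilde E$. Any two regions contain a common $E_0$. So the quantity
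$$\frac{Z(F;E)}{Z(F_0;E)}\exp\Big(-\frac c2\big(m_\HH(F,\widetilde E)-m_\HH(F_0,\widetilde E)\big)\Big)$$
does not depend on $E$, up to a factor $1+o(1)$. Call it $a_F/a_{F_0}$. Choose $a_{F_0}$ and $\Lambda$ so that both claims are equalities for $F=F'=F_0$. Changing first one cap and then the other, we obtain both claims in general.

Every hull containing a large enough half-disc is a limit of hulls of caps. So by Lemma~\ref{lem:vir}, an orthonormal basis of $\bigoplus_{k\le n}\cV_k$ consisting of eigenvectors of $L_0$ can be approximated by finite combinations of the $V_F$ of caps. The same combinations of the $v_F/a_F$, and of the $u_F/a_F$, are almost orthonormal. The matrix of $M/\Lambda$ between them is close to that of $e^{-\beta L_0/2}$. The min-max principle finishes the proof.
\end{proof}

\begin{lem}\label{lem:trace}
For all small enough meshes, $Z(\cA)\le\ell^C\Lambda^2\exp(c\pi^2/6\beta)$.
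\end{lem}

\begin{proof}
Put $k(t):=\langle V_{F_0},e^{-tL_0}V_{F_0}\rangle$. By the choice of $\Lambda$ and $a_{F_0}$,
$$Z(\cA\setminus S_\pm)=\Lambda a_{F_0}^2k(\beta/2),\qquad Z(\cA\setminus(S_+\cup S_-))=a_{F_0}^4k(0)^2 .$$
Therefore
\begin{equation}\label{Y}
\frac{Z(\cA)}{\Lambda^2}=Y\,\frac{k(\beta/2)^2}{k(0)^2},\qquad
Y:=\frac{Z(\cA)\,Z(\cA\setminus(S_+\cup S_-))}{Z(\cA\setminus S_+)\,Z(\cA\setminus S_-)} .
\end{equation}

To estimate $Y$ we fill the hole. Let $S'_\pm:=S_\pm\cap\{|y|\ge4r\}$ and $I_\pm:=S_\pm\setminus S'_\pm$. Let $Y'$ be the same ratio for the square $Q_R$ and the sets $S'_\pm$. Write $\phi=\phi_{Q_R}$, and use the name of a set for the event that it is open. By \eqref{remove}, up to a bounded factor $Y/Y'$ equals
$$\frac{\phi(Q_r\mid S'_+,S'_-)\,\phi(Q_r)}{\phi(Q_r\mid S'_+)\,\phi(Q_r\mid S'_-)}\cdot
\frac{\phi(I_+\mid Q_r,S'_+,S'_-)}{\phi(I_+\mid Q_r,S'_+)}\cdot
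\frac{\phi(I_-\mid Q_r,I_+,S'_+,S'_-)}{\phi(I_-\mid Q_r,S'_-)} .$$
In each fraction the conditionings agree within distance $r/2$ of the set in question. So by \eqref{shield} all three fractions are bounded.

Proposition~\ref{prop:anomaly} gives $\log Y'\to\frac c2m_{Q_R}(S'_+,S'_-)$. The loops in $Q_R$ that meet $Q_r$ and leave $Q_{2r}$ have measure $O(\log\ell)$, see \cite{FL}. Hence for small meshes
\begin{equation}\label{Y2}
\log Y\le\frac c2\,m_\cA(S_+,S_-)+C\log\ell .
\end{equation}

The lifts of $S_+$ and $S_-$ form an alternating sequence $S_j$, $j\in\mathbb Z$, of strips crossing $\HH$. By Lemma~\ref{lem:vir},
$$\log k(0)=\frac c2\,m_\HH(S_j,S_{j+1}),\qquad \log k(\beta/2)=\frac c2\,m_\HH(S_j,S_{j+2}).$$
A contractible loop meeting both $S_\pm$ lifts to a loop meeting $n\ge2$ consecutive strips. Among them there are $n-1$ pairs $(S_j,S_{j+1})$ and $n-2$ pairs $(S_j,S_{j+2})$. Since the lift is defined up to $j\mapsto j+2$, these loops contribute exactly $2\log k(0)-2\log k(\beta/2)$ to $\frac c2m_\cA(S_+,S_-)$.

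The non-contractible loops are counted using the heat kernel of the cylinder. Their measure is
$$\sum_{j\ne0}\sum_{n\ge1}\int_0^\infty\frac{\beta\,e^{-j^2\beta^2/4t-n^2t}}{\sqrt{4\pi t}}\,\frac{dt}t
=\sum_{j\ne0}\sum_{n\ge1}\frac{e^{-n|j|\beta}}{|j|}\le\frac{\pi^2}{3\beta}.$$
Substituting both contributions into \eqref{Y2} and \eqref{Y} proves the lemma.
\end{proof}

\begin{prop}\label{prop:block}
For every large $\ell=\log(R/r)$, and all $r$ large enough depending on $\ell$,
$$\Big|\cS(r,R)-\frac c6\,\ell\Big|\le2\ell^{9/10}.$$
\end{prop}

\begin{proof}
Take $n:=\lfloor c\pi^2/6\beta^2\rfloor$. Then $\beta n$ and $c\pi^2/6\beta$ both equal $c\ell/12+O(1)$, while $2\pi\sqrt{cn/6}=c\ell/6+O(1)$. By \eqref{cardy} and Lemmas~\ref{lem:gram} and~\ref{lem:trace}, there is an even $m\ge\ell^{-C}e^{c\ell/6}$ such that
$$p_i\ge\ell^{-C}e^{-c\ell/6}\qquad\text{for all }i\le m .$$
These eigenvalues show that $X(r,R)\le c\ell/6+C\log\ell$ with probability at least $\ell^{-2C}$. Those with $i>m/2$ show, by \eqref{tail}, that $X(r,R)>\log(m/2)$ with probability at least $\ell^{-2C}/2$.

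By \eqref{conc} with $B>2C$, each of these two events intersects the event $|X(r,R)-\cS(r,R)|\le\ell^{9/10}$. This gives both bounds.
\end{proof}

\section{Passing to a limit}\label{sec:limit}

We can now prove Theorem~\ref{thm:main}. Fix a large $\ell_0$, and let $s\to\infty$ along powers of two. Halve $\cA(0,s)$ on the logarithmic scale, then halve the pieces, and continue until all logarithmic ratios are comparable to $\ell_0$. The errors in \eqref{additive} add up to at most
$$C\,\frac{\log\ell_0}{\ell_0}\,\log s .$$
The final pieces have finitely many possible ratios. So Proposition~\ref{prop:block} applies to all of them except a bounded number, and the exceptions have bounded entropy by \eqref{moment}. Hence
$$\limsup_{s\to\infty}\Big|\frac{\cS(0,s)}{\log s}-\frac c6\Big|\le C\ell_0^{-1/10}.$$
Since $\ell_0$ is arbitrary, $\cS(0,s)/\log s\to c/6$. By \eqref{conc}, also $X(0,s)/\log s\to c/6$ in probability.

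Apply the second part of Proposition~\ref{prop:add} with $K$ comparable to $\log L$. It shows that $X_L/\log L\to c/3$ in probability, uniformly in $N\ge2L$. This is the second claim of the theorem. By \eqref{moment} the variables $X_L/\log L$ are uniformly integrable, so their means $\cS_L/\log L$ also tend to $c/3$. \qed

\appendix
\section{A priori estimates}\label{app:apriori}

We use the FKG inequality, the domain Markov property and the comparison of boundary conditions \cite{Gri}, which hold on any finite graph. We also use the crossing estimates of \cite{DST}, valid for $1\le q\le4$. They say that a rectangle of given shape, at a proportional distance from the boundary, is crossed with probability bounded below, uniformly in the boundary conditions. The same holds for dual crossings.

In particular, a neck of ratio $K$ contains both an open and a dual circuit with probability $1-O(K^{-\alpha})$, whatever the configuration outside it. By monotonicity, open crossings may also be required to reach a wired boundary. We never need open paths reaching a free boundary.

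Let $U\supset S$ be a set of tiles, and let $\cE$ be the event that $S$ is open. Denote by $\phi^0_U$ and $\phi^1_U$ the measures in $U$ with free and with wired conditions on the part of $\partial U$ that is not already wired. Whatever the configuration outside $U$, the probability of $\cE$ lies between $\phi^0_U(\cE)$ and $\phi^1_U(\cE)$.

A \emph{shield} is a collection of open paths in $U\setminus S$ which, together with the already wired boundary, forms a connected set separating $S$ from the rest of $\partial U$. Given the outermost shield, $S$ lies in a wired subdomain of $U$. Hence
\begin{equation}\label{shield}
\phi^1_U(\cE)\ge\phi^0_U(\cE)\ge\phi^0_U(\text{a shield exists})\,\phi^1_U(\cE).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:neck}]
For the hole take $U=Q_{Kr}$. An open circuit is a shield, so $\phi_\Sigma(\cE)=\phi^1_U(\cE)(1+O(K^{-\alpha}))$.

For the ring take $U=\cA(r/K,Kr)$. Look for open circuits in $\cA(r/K,r/\sqrt K)$ and in $\cA(\sqrt Kr,Kr)$, and condition on those farthest from $S$. The two circuits may or may not be connected outside the region between them. This affects the weights in that region by a factor which is constant as soon as a dual circuit separates them. Such a dual circuit exists with probability $1-O(K^{-\alpha})$, both with and without conditioning on $\cE$. So the same conclusion holds.

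It remains to account for the corrections to \eqref{remove}. In the Potts case the correction is a factor $1/q$ if $S$ is not connected to $\partial\Sigma$. In the Heisenberg case it is the factor $q^{-g(\omega)}$, and $g(\omega)=0$ whenever the neck contains a dual circuit. Both are constant once dual circuits surround $S$. This again has probability $1-O(K^{-\alpha})$, with or without conditioning on $\cE$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reglue}]
The glued segments of $\Sigma'$ have the same lenses as those of $\Sigma$. Remove from both surfaces the tiles within distance two of the segments. What is left is the same surface. By \eqref{remove}, it suffices to compare the probabilities that all the removed tiles are open.

Condition on the segments one at a time. Each factor lies between $\phi^0_U(\cE)$ and $\phi^1_U(\cE)$, where $U$ is the lens. Two open paths joining the ends of the lens, one on each side of the segment, form a shield. They can be built from crossings of $O(\log K)$ rectangles of bounded shape. So they exist with probability at least $K^{-C}$, and \eqref{shield} finishes the proof.
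\end{proof}

\section{Hulls and the Virasoro algebra}\label{app:vir}

Here we prove Lemma~\ref{lem:vir}. The construction and the formula for the scalar product are those of Bauer and Bernard \cite{BB}.

Let $g_F(z)=z+O(1/z)$ map $\HH\setminus F$ onto $\HH$. The group of such Laurent series acts on $\prod_n\cV_n$, with Lie algebra spanned by the $L_{-n}$, $n\ge2$. Let $G_F$ be the operator representing $g_F$. Along a Loewner chain with driving function $W$ it satisfies
$$\partial_tG=-2G\,\Theta(W_t),\qquad \Theta(x):=\sum_{n\ge2}x^{n-2}L_{-n}.$$
Its matrix elements are polynomials in the Laurent coefficients of $g_F$, and $G_F-1$ strictly raises the degree. Put $V_F:=G_F|0\rangle$, where $|0\rangle$ is the vacuum. By homogeneity $V_{tF}=t^{L_0}V_F$.

The Virasoro Wick theorem of \cite{BB} gives the following identity of power series in the scale of $F$:
$$\log\langle V_F,V_{F'}\rangle=-\frac c6\int Sh_t(W_t)\,dt .$$
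The integral is taken along a Loewner chain generating $F$, and $Sh_t$ is the Schwarzian derivative of the map uniformizing the complement of $g_t(F'^*)$. By \cite{LW} the right hand side equals $\frac c2m_\HH(F,F'^*)$.

The series converges for our hulls. Indeed, decomposing a loop into its passages between the two sets writes $m_\HH(tF,F^*)$ as minus the logarithm of a Fredholm determinant of hitting kernels. This is analytic in $t$ near the whole segment $[0,1]$. The coefficients of $\langle t^{L_0}V_F,V_F\rangle$ are nonnegative by unitarity. By Pringsheim's theorem the series converges for some $t>1$, so $V_F$ has finite norm.

To prove the density, let $u=\sum u_n$ be orthogonal to $V_F$ for all hulls $F$ containing the half-disc $F_1$ of radius $\varrho_0$. If $F$ is a hull containing a slightly larger half-disc, then $tF$ contains $F_1$ for $t$ near $1$. Thus $\sum t^n\langle u_n,V_F\rangle$ vanishes for such $t$, and every $u_n$ is orthogonal to $V_F$.

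Fix a half-disc $F$ slightly larger than $F_1$. Grow it by Loewner chains with constant driving values $x_1,\dots,x_k$, for short times. The $x_i$ may be chosen freely in the open interval which is the image under $g_F$ of the real points between $F$ and $1$. Differentiating in the times, we get
$$\langle u_n,\,G_F\,\Theta(x_1)\cdots\Theta(x_k)|0\rangle\rangle=0 .$$
The left side is a polynomial in the $x_i$, so all its coefficients vanish. Take a monomial $w=L_{-n_1}\cdots L_{-n_k}|0\rangle$ of degree $n$, with all $n_i\ge2$. The component of degree $n$ of $G_Fw$ is $w$, so $u_n$ is orthogonal to $w$. These monomials span $\cV_n$, and therefore $u=0$. \qed

\end{document}
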